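\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\Bb{\mathsf{B}}
\newcommand\de{\delta}
\newcommand\ep{\varepsilon}
\newcommand\Ex{\mathsf{E}}
\newcommand\Gp{\mathfrak{G}}
\newcommand\msf{\mathsf{m}}
\newcommand\Prob{\mathsf{Pr}}
\newcommand\R{\mathbb R}
\newcommand\uno{\mathbf{1}}
\newcommand\wh{\widehat}
\newcommand\Xx{\mathsf{X}}
\newcommand\Z{\mathbb Z}

\numberwithin{equation}{section}
\newtheoremstyle{slanted}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{upright}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{slanted}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{upright}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{rmks}[equation]{Remarks.}

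\begin{document}
\title[The exponent $3/2$]{Critical random walks on non-amenable spaces
and the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Xx$ be a proper metric space with a linear isoperimetric inequality.
We study Markov chains on $\Xx$ which are invariant under a cocompact group of
isometries and whose transition densities $p_n$ satisfy a local Harnack
condition. If $\rho$ is the spectral radius, we prove that
$\sum_{k\ge n}\rho^{-k}p_k(x,y)=O(n^{-1/2})$, and that
$p_n(x,y)=O(\rho^n n^{-3/2})$ when the chain is reversible. Both exponents
are optimal.

The first part derives these bounds from a differential inequality for the
Green function. It needs neither hyperbolicity nor unimodularity.

In the second part, we deduce the folklore conjecture that
$p_n(x,x)=O(\rho^n n^{-3/2})$ for simple random walk on every transient
vertex-transitive graph. We also treat locally compact groups and the heat
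kernel of non-amenable coverings of compact manifolds.

Finally, we obtain the optimal rate of transience for the hyperbolic
extension of the affine stochastic recursion, under an absolute continuity
assumption and with no moment condition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Two classical examples lead to the question of this paper.

The first is the \emph{affine stochastic recursion} $Y_0^x=x$,
$Y_n^x=A_nY_{n-1}^x+B_n\,$, where the pairs $(A_n,B_n)$ are i.i.d.\ in
$(0,\infty)\times\R$. In the critical case $\Ex(\log A_n)=0$, its local
contractivity goes back to {\sc Babillot, Bougerol and Elie}~\cite{BBE}; see
{\sc Aoun, Brofferio and Peign\'e}~\cite{ABP} for higher dimensions.
{\sc Peign\'e and Woess}~\cite[\S\S7--8]{PW} lift any stochastic dynamical
system (SDS) of Lipschitz mappings to a \emph{hyperbolic extension}. Under
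moment and non-degeneracy conditions, they show that transience of the
extension forces local contractivity. Their model case is
\begin{equation}\label{eq:ext}
\wh Y_n^{x,a}=(Y_n^x\,,\,A_n\cdots A_1a),
\end{equation}
an SDS of isometries of the hyperbolic plane. It is only polynomially
transient. Under suitable density and moment hypotheses, {\sc Le Page and
Peign\'e}~\cite{LP} proved that its return probabilities are of order
$n^{-3/2}$.

The second is simple random walk on the regular tree of degree $q+1\ge3$.
At even times $n$, its return probability is of order $\rho^nn^{-3/2}$, where
$\rho=2\sqrt q/(q+1)$.

The two examples share a mechanism. Once the exponential rate has been removed
by a change of measure, the horocyclic height is a centered random walk, and a
return to the origin essentially requires an excursion of that walk in a
half-line. A general space carries no such height. Nevertheless, it is a
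folklore conjecture, recorded by {\sc Tang}~\cite{Ta}, that simple random walk
on \emph{every} transient vertex-transitive graph satisfies
\begin{equation}\label{eq:conj}
p_n(x,x)\le C\rho^n\,n^{-3/2},\qquad\text{where}\quad
\rho=\limsup_{n\to\infty}p_n(x,x)^{1/n}.
\end{equation}

For amenable graphs, \eqref{eq:conj} follows from the theory of volume growth
and heat kernels; see {\sc Varopoulos, Saloff-Coste and Coulhon}~\cite{VSC}
and {\sc Woess}~\cite{Wo}. Those methods do not detect polynomial factors when
$\rho<1$. In that case, {\sc Guivarc'h}~\cite{Gu} proved for groups that
$\sum_n\rho^{-n}p_n(x,x)<\infty$; see \cite[\S7]{Wo} for graphs. This gives
$p_n(x,x)=o(\rho^n/n)$, which is the best general bound known to us.

Much more is known in special geometries. The exact order $\rho^nn^{-3/2}$ was
obtained by {\sc Lalley}~\cite{La} for free groups, by {\sc Gou\"ezel and
Lalley}~\cite{GL} for cocompact Fuchsian groups, and by
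{\sc Gou\"ezel}~\cite{Go} for non-elementary hyperbolic groups.
{\sc Ledrappier and Lim}~\cite{LL} proved the analogue for Brownian motion on
universal coverings of compact, negatively curved manifolds. Faster decay
occurs on semisimple Lie groups ({\sc Bougerol}~\cite{Bo}) and on some free
products ({\sc Cartwright}~\cite{Ca}). {\sc Tang}~\cite{Ta} proved
\eqref{eq:conj} for graphs with a closed, transitive, amenable and
non-unimodular group of automorphisms.

\medskip

We prove \eqref{eq:conj} in full. The main result, Theorem \ref{thm:main},
concerns Markov chains on a non-amenable proper metric space that are invariant
under a cocompact group of isometries. This setting includes non-reversible
chains, and it contains both the hyperbolic plane and the tree.

The proof compares three power series in a variable $r<1/\rho$. They are the
generating functions $g$, $b$ and $T$ of the loops at the origin with no, one
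and two further marked points. We show that
\begin{equation}\label{eq:idea}
b^3\le C\,g^2\,T.
\end{equation}
Up to harmless factors, $b$ and $T$ are the first two derivatives of $g$, and
\eqref{eq:idea} can be integrated. To see why it should hold, attach three
loops to a common centre, each with one marked point. This ``tripod'' is a
loop through three marked points, that is, a triangle. We have to bound the
number of ways in which a given triangle arises from a tripod.

The use of such a differential inequality comes from \cite{GL} and \cite{Go}.
There, $T$ is shown to be comparable with $b^3$ by means of Ancona's
inequalities, which depend on hyperbolicity. Our contribution is that
one half of this comparison needs only isoperimetry. We count a centre only to
the extent that two of the arms leave it in different directions, as measured
by ratios of Green functions. A Hardy inequality bounds the number of such
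centres, and non-amenability shows that a positive proportion of all tripods is
counted.

In Part I, \S\ref{sec:green} describes the setting, \S\ref{sec:tripod} proves
\eqref{eq:idea}, and \S\ref{sec:exponent} deduces the main theorem. These
sections are self-contained. Part II treats graphs and groups
(\S\ref{sec:graphs}) and the heat kernel (\S\ref{sec:heat}). In
\S\ref{sec:affine} we come back to the extension \eqref{eq:ext}, and we end with
remarks on sharpness and on what is left open.

\bigskip
\begin{center}
{\large\bf PART I. A differential inequality for the Green function}
\end{center}

\section{Homogeneous random walks}\label{sec:green}

Let $(\Xx,d)$ be a proper metric space with a reference point $o$, and let
$\Bb(x,t)$ be the closed ball with centre $x$ and radius $t$. We fix a group
$\Gamma$ of isometries which is \emph{cocompact}: for some $t$, the
$\Gamma$-translates of $\Bb(o,t)$ cover $\Xx$. We also fix a $\Gamma$-invariant
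Radon measure $\msf$ with full support, and write $dx$ for $d\msf(x)$. By
cocompactness, for each $t>0$ the volumes $\msf\bigl(\Bb(x,t)\bigr)$ are bounded
away from $0$ and $\infty$, uniformly in $x$.

\begin{dfn}\label{def:hom}
A \emph{homogeneous random walk} is a Markov chain on $\Xx$ with a bounded,
$\Gamma$-invariant Borel transition density $p(x,y)$ with respect to $\msf$,
whose $n$-step densities $p_n$ satisfy the following Harnack condition.

\smallskip\noindent
(H) For each $t>0$ there are $k$ and $C$ such that, with
$\bar p=p_1+\dots+p_k\,$,
$$
\bar p(x,x')\ge 1/C,\qquad p(x',y)\le C\,\bar p(x,y),\qquad
p(y,x')\le C\,\bar p(y,x)
$$
for all $x,x',y$ with $d(x,x')\le t$.

\smallskip\noindent
The walk is \emph{reversible} if $M(x)p(x,y)=M(y)p(y,x)$ for some Borel
function $M:\Xx\to(0,\infty)$. We do not require $M$ to be $\Gamma$-invariant.
\end{dfn}

When $\Xx$ is discrete and $\msf$ is the counting measure, (H) just means
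irreducibility. Indeed, the pairs $(x,x')$ with $d(x,x')\le t$ form finitely
many $\Gamma$-orbits, and we have $p_{j+1}(x,y)\ge p_j(x,x')p(x',y)$ and
$p_{j+1}(y,x)\ge p(y,x')p_j(x',x)$. So in this case the jumps may have
arbitrary tails.

\begin{dfn}\label{def:nonam}
The space $\Xx$ is \emph{non-amenable} if there are $t_0,\kappa>0$ such that
every integrable function $F\ge0$ satisfies
$$
\int_{\Xx}\int_{\Bb(w,t_0)}|F(s)-F(w)|\,ds\,dw\ge\kappa\int_{\Xx}F(w)\,dw.
$$
\end{dfn}

For a graph with positive Cheeger constant, this holds with $t_0=1$, as one
sees by applying the isoperimetric inequality to the level sets of $F$.

The \emph{spectral radius} of the walk is $\rho=\limsup_n p_n(o,o)^{1/n}$. We
have $\rho\le1$, because $p_n\le\sup p$. To see that $\rho>0$, use (H) with
$t=2$. The $j$-th iterate of $\bar p$ at $(o,o)$ is at least
$C^{-j}\msf\bigl(\Bb(o,1)\bigr)^{j-1}$, and it is at most
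$k^j\max_{j\le n\le kj}p_n(o,o)$. We set $R=1/\rho\in[1,\infty)$.

\emph{Throughout Part I, $r\in[1/2\,,R)$, and $c,C$ denote positive constants
which do not depend on $r$ or on the points of $\Xx$ under consideration.}

Let $Qf(x)=r\int p(x,y)f(y)\,dy$, and define
$$
G(x,y)=\sum_{n=1}^\infty r^np_n(x,y),\qquad H(x,y)=G(x,y)\,G(y,x),\qquad
b(w)=\int H(w,y)\,dy.
$$
Thus $\int G(x,y)f(y)\,dy=\sum_{n\ge1}Q^nf(x)$ for $f\ge0$, and
$QG(\cdot,y)\le G(\cdot,y)$. The three series of the introduction are
\begin{equation}\label{eq:gbT}
\begin{aligned}
g&=G(o,o)=\sum_{n\ge1}r^np_n(o,o),\\
b&=b(o)=\sum_{n\ge2}(n-1)\,r^np_n(o,o),\\
T&=\iint G(o,y)G(y,z)G(z,o)\,dy\,dz=\sum_{n\ge3}\binom{n-1}{2}r^np_n(o,o).
\end{aligned}
\end{equation}
They are finite, since $r<R$.

\begin{lem}\label{lem:harnack}
For each $t>0$ there is $C_t$ such that $d(x,x')\le t$ implies
$$
G(x',y)\le C_t\,G(x,y),\qquad G(y,x')\le C_t\,G(y,x),\qquad
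1/C_t\le G(x,x')\le C_t\,g
$$
for all $y$. Moreover, $g\ge c$, $b>0$, and $c\,b\le b(w)\le C\,b$ for all $w$.
\end{lem}

\begin{proof}
Apply (H) to the first step, respectively the last step. For $n\ge1$, this gives
\begin{equation}\label{eq:shift}
p_n(x',y)\le C\sum_{j=0}^{k-1}p_{n+j}(x,y),\qquad
p_n(y,x')\le C\sum_{j=0}^{k-1}p_{n+j}(y,x).
\end{equation}
Multiply by $r^n\le2^kr^{n+j}$ and sum over $n$ to get the first two
inequalities. Next, $G(x,x')\ge2^{-k}\bar p(x,x')\ge2^{-k}/C$, so that $g\ge c$
and $b>0$. Finally, an element of $\Gamma$ moves any given point to within a
fixed distance of $o$. Hence the first two inequalities yield
$G(x,x')\le C_t\,g$, after enlarging $C_t\,$, as well as the bounds for $b(w)$.
\end{proof}

In particular, $G$ is positive and finite everywhere. For discrete chains, the
next estimate is the usual first passage inequality.

\begin{lem}\label{lem:passage}
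For all $x,w,y\in\Xx$, we have $\;G(x,w)\,G(w,y)\le C\,g\,G(x,y)$.
\end{lem}

\begin{proof}
Let $U=\Bb(w,1)$, $f=\uno_U\,G(\cdot,y)$ and $f_N=\sum_{n=0}^NQ^nf$. For
$x\in U$, Lemma \ref{lem:harnack} gives
$$
f_N(x)\le G(x,y)+\int_UG(x,u)G(u,y)\,du\le C\,g\,G(x,y).
$$
Denote the right hand side by $v(x)$, so that $Qv\le v$. We claim that
$f_N\le v$ on all of $\Xx$. Outside $U$ we have $f_0=0$. If $f_N\le v$ on
$\Xx$, then outside $U$ we have $f_{N+1}=Qf_N\le Qv\le v$. The claim follows by
induction.

Letting $N\to\infty$, we obtain $\int_UG(x,u)G(u,y)\,du\le C\,g\,G(x,y)$ for
every $x\in\Xx$. By Lemma \ref{lem:harnack}, the integral is at least
$c\,\msf(U)\,G(x,w)G(w,y)$.
\end{proof}

\section{Tripods and triangles}\label{sec:tripod}

For the rest of Part I, $\Xx$ is non-amenable, with $t_0$ and $\kappa$ as in
Definition \ref{def:nonam}. For Borel functions $u,v:\Xx\to(0,\infty)$, set
$$
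\de_{u,v}(w)=\int_{\Bb(w,t_0)}
\left(\sqrt{\frac{u(s)}{u(w)}}-\sqrt{\frac{v(s)}{v(w)}}\,\right)^{\!2}ds.
$$
This measures how far $u$ and $v$ are from being proportional near $w$.

The geometric mean of two superharmonic functions is strictly superharmonic
where they are not proportional. This is the well-known source of Hardy
weights; compare {\sc Devyver, Fraas and Pinchover}~\cite{DFP} and
{\sc Keller, Pinchover and Pogorzelski}~\cite{KPP}. We use it in the following
form.

\begin{lem}\label{lem:hardy}
If $Qu\le u$ and $Qv\le v$, then for every $z\in\Xx$,
$$
\int G(z,w)\,\de_{u,v}(w)\sqrt{u(w)v(w)}\,dw\le C\sqrt{u(z)v(z)}.
$$
The same holds when $p(x,y)$ is replaced by $p(y,x)$ in the definitions of $Q$
and $G$.
\end{lem}

\begin{proof}
Let $f=\sqrt{uv}$. Expanding the square and using $Q^ju\le u$, $Q^jv\le v$, we
get for $j\ge1$
$$
0\le\int r^jp_j(w,s)
\left(\sqrt{\frac{u(s)}{u(w)}}-\sqrt{\frac{v(s)}{v(w)}}\,\right)^{\!2}ds
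\le2-2\,\frac{Q^jf(w)}{f(w)}\,.
$$
In particular, $Q^jf\le f$. Let $k$ belong to $t=t_0$ in (H). Then
$\sum_{j=1}^kr^jp_j(w,s)\ge c$ for $s\in\Bb(w,t_0)$, whence
$$
\de_{u,v}\,f\le C\sum_{j=1}^k(f-Q^jf).
$$
For every $N$, telescoping gives
$$
\sum_{n=1}^NQ^n(f-Q^jf)\le\sum_{n=1}^jQ^nf\le j\,f.
$$
Therefore $\sum_{n\ge1}Q^n(\de_{u,v}f)\le Cf$, which is the assertion. We have
not used that $p$ is stochastic, and (H) is preserved by transposition. So the
proof also applies to the transposed kernel.
\end{proof}

For $x,y\in\Xx$, we compare the two incoming and the two outgoing Green
functions:
$$
D_{x,y}=\de_{G(\cdot,x),G(\cdot,y)}+\de_{G(x,\cdot),G(y,\cdot)}\,.
$$
The tripod with centre $w$ and ends $x,y,z$ has weight $H(w,x)H(w,y)H(w,z)$.
We first sum over the centres, keeping the ends fixed.

\begin{pro}\label{pro:upper}
For all $x,y,z\in\Xx$,
$$
\int D_{x,y}(w)\,H(w,x)H(w,y)H(w,z)\,dw\le C\,g^2\sqrt{H(x,y)H(y,z)H(z,x)}.
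$$
\end{pro}

\begin{proof}
Write $H(w,x)H(w,y)H(w,z)=I(w)J(w)$, where
$$
\begin{aligned}
I(w)&=G(z,w)\sqrt{G(w,x)G(w,y)},\\
J(w)&=G(w,z)\,G(x,w)\,G(y,w)\sqrt{G(w,x)G(w,y)}.
\end{aligned}
$$
The square of $J(w)$ is the product of the four terms
$$
G(x,w)G(w,z),\quad G(y,w)G(w,z),\quad G(x,w)G(w,y),\quad G(y,w)G(w,x).
$$
Applying Lemma \ref{lem:passage} to each of them, we find that
$$
J(w)\le C\,g^2\sqrt{G(x,z)\,G(y,z)\,G(x,y)\,G(y,x)}
$$
for all $w$. On the other hand, Lemma \ref{lem:hardy} gives
$$
\int\de_{G(\cdot,x),G(\cdot,y)}(w)\,I(w)\,dw\le C\sqrt{G(z,x)\,G(z,y)}.
$$
The product of these two bounds is the required estimate for the first summand
of $D_{x,y}\,$. Transposing $p$ interchanges the two summands and leaves $H$,
$g$ and the statement of Lemma \ref{lem:passage} unchanged. So the second
summand obeys the same bound.
\end{proof}

Next, we show that the factor $D_{x,y}$ is not small on average. This is the
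only place where the isoperimetric inequality is used.

\begin{pro}\label{pro:lower}
We have $\;\displaystyle\iint D_{o,y}(w)\,H(w,o)\,H(w,y)\,dy\,dw\ge c\,b^2$.
\end{pro}

\begin{proof}
Let $F(w)=H(w,o)/b(w)$. Since $\int H(w,o)\,dw=b$, Lemma \ref{lem:harnack}
shows that $c\le\int F(w)\,dw\le C$. By non-amenability and the
Cauchy--Schwarz inequality,
$$
\kappa^2\Bigl(\int F\Bigr)^2\le
\Bigl(\sup_w\msf\bigl(\Bb(w,t_0)\bigr)\int F\Bigr)
\int\int_{\Bb(w,t_0)}\frac{\bigl(F(s)-F(w)\bigr)^2}{F(w)}\,ds\,dw.
$$
Hence
\begin{equation}\label{eq:fisher}
\int\int_{\Bb(w,t_0)}\frac{\bigl(F(s)-F(w)\bigr)^2}{F(w)}\,ds\,dw\ge c.
\end{equation}

For $s\in\Bb(w,t_0)$ and $y\in\Xx$, put
$$
\alpha_y=\sqrt{\frac{G(s,y)}{G(w,y)}}\,,\qquad
\beta_y=\sqrt{\frac{G(y,s)}{G(y,w)}}\,,\qquad
e_y(w,s)=(\alpha_o-\alpha_y)^2+(\beta_o-\beta_y)^2.
$$
Then $D_{o,y}(w)=\int_{\Bb(w,t_0)}e_y(w,s)\,ds$ and
$H(s,y)/H(w,y)=\alpha_y^2\beta_y^2$. By Lemma \ref{lem:harnack}, the pairs
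$(\alpha_y,\beta_y)$ lie in a fixed compact square, on which
$(\alpha,\beta)\mapsto\alpha^2\beta^2$ is Lipschitz. Therefore
$$
\left(\frac{H(s,o)}{H(w,o)}-\frac{H(s,y)}{H(w,y)}\right)^{\!2}\le C\,e_y(w,s).
$$
We average over $y$ with the probability measure $H(w,y)\,dy/b(w)$. Under this
measure, the mean of $H(s,y)/H(w,y)$ is $b(s)/b(w)$. Thus, by Jensen's
inequality,
$$
\frac{b(s)^2}{b(w)^2}\left(\frac{F(s)}{F(w)}-1\right)^{\!2}
=\left(\frac{H(s,o)}{H(w,o)}-\frac{b(s)}{b(w)}\right)^{\!2}
\le\frac{C}{b(w)}\int e_y(w,s)\,H(w,y)\,dy.
$$
Multiply by $F(w)$ and recall that $b(w)$ and $b(s)$ are comparable with $b$.
We obtain
$$
\frac{\bigl(F(s)-F(w)\bigr)^2}{F(w)}\le
\frac{C}{b^2}\,H(w,o)\int e_y(w,s)\,H(w,y)\,dy.
$$
Now integrate over $s\in\Bb(w,t_0)$ and $w\in\Xx$, and compare with
\eqref{eq:fisher}.
\end{proof}

\begin{thm}\label{thm:ineq}
For a homogeneous random walk on a non-amenable space, there is $C$ such that
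the series \eqref{eq:gbT} satisfy $\,b^3\le C\,g^2\,T\,$ for all
$r\in[1/2\,,R)$.
\end{thm}

\begin{proof}
Take $x=o$ in Proposition \ref{pro:upper} and integrate over $y$ and $z$. The
left hand side becomes
$$
\iint D_{o,y}(w)\,H(w,o)\,H(w,y)\,b(w)\,dy\,dw\ge c\,b^3,
$$
by Lemma \ref{lem:harnack} and Proposition \ref{pro:lower}. On the right hand
side,
$$
H(o,y)H(y,z)H(z,o)=\bigl[G(o,y)G(y,z)G(z,o)\bigr]\,
\bigl[G(o,z)G(z,y)G(y,o)\bigr].
$$
Each bracket has integral $T$. By the Cauchy--Schwarz inequality, the square
root of their product has integral at most $T$.
\end{proof}

\section{The exponent $3/2$}\label{sec:exponent}

It remains to integrate the inequality. Consider the power series
$$
\gamma(r)=\sum_{n\ge1}p_n(o,o)\,r^{n-1},
$$
whose radius of convergence is $R$.

\begin{pro}\label{pro:sqrt}
We have $\gamma(R)<\infty$, and $\gamma(R)-\gamma(r)\le C\sqrt{R-r}$ for
$r\in[1/2\,,R)$.
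\end{pro}

\begin{proof}
By \eqref{eq:gbT}, $g=r\gamma$, $b=r^2\gamma'$ and $T=r^3\gamma''/2$. In
particular, $\gamma$ and $\gamma'$ are positive. Theorem \ref{thm:ineq} provides
$c_0>0$ such that
$$
\frac{\gamma''}{(\gamma')^2}\ge c_0\,\frac{\gamma'}{\gamma^2}
\quad\text{on }[1/2\,,R).
$$
This means that $1/\gamma'-c_0/\gamma$ is non-increasing. Its limit at $R$ is at
least $-c_0/\gamma(R)$, where $1/\infty=0$. Hence
\begin{equation}\label{eq:ode}
\frac1{\gamma'(r)}\ge c_0\left(\frac1{\gamma(r)}-\frac1{\gamma(R)}\right).
\end{equation}
If $\gamma(R)$ were infinite, then $(\log\gamma)'\le1/c_0$ on the bounded
interval $[1/2\,,R)$, a contradiction. So $\gamma(R)<\infty$.

Let $\eta(r)=\gamma(R)-\gamma(r)$. By \eqref{eq:ode},
$-\eta\,\eta'\le\gamma(R)^2/c_0\,$. Integrating from $r$ to $R$ gives
$\eta(r)^2\le2\gamma(R)^2(R-r)/c_0\,$.
\end{proof}

\begin{thm}\label{thm:main}
Consider a homogeneous random walk with spectral radius $\rho$ on a
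non-amenable space $\Xx$. For every compact set $K\subset\Xx$ there is $C$ such
that the following hold for all $x,y\in K$ and $n\ge1$.
\\[5pt]
\emph{(a)} $\quad\displaystyle\sum_{k=n}^\infty\rho^{-k}\,p_k(x,y)\le C\,n^{-1/2}.$
\\[5pt]
\emph{(b)} If the walk is reversible, then $\;p_n(x,y)\le C\,\rho^n\,n^{-3/2}$.
\end{thm}

\begin{proof}
By two applications of \eqref{eq:shift}, there are $C$ and $l$, depending on
$K$, such that $p_n(x,y)\le C\sum_{j=0}^lp_{n+j}(o,o)$ on $K\times K$. So we may
assume that $x=y=o$. Write $q_n=\rho^{-n}p_n(o,o)$.

\smallskip
(a) Let $n\ge2$ and $r=R(1-1/n)$. For $k>n$, we have
$1-(r/R)^{k-1}\ge1-1/e$. Proposition \ref{pro:sqrt} yields
$$
\frac{1-1/e}{R}\sum_{k>n}q_k\le\gamma(R)-\gamma(r)\le C\sqrt{R/n}\,.
$$

(b) The kernel $\tilde p(x,y)=M(x)^{1/2}p(x,y)M(y)^{-1/2}$ is symmetric, and its
iterates agree with those of $p$ on the diagonal. Thus
$p_{i+j}(o,o)=\int\tilde p_i(o,y)\,\tilde p_j(o,y)\,dy$, and therefore
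\begin{equation}\label{eq:logconvex}
q_{2i}>0\qquad\text{and}\qquad q_{i+j}^2\le q_{2i}\,q_{2j}\qquad(i,j\ge1).
\end{equation}
In particular, the ratios $q_{2n+2}/q_{2n}$ are non-decreasing. Since
$(q_{2n})$ is bounded by (a), they are all at most $1$. Hence
$$
n\,q_{4n}\le\sum_{k=n}^{2n}q_{2k}\le C\,n^{-1/2}.
$$
By monotonicity, $q_{2n}\le Cn^{-3/2}$ for all $n$. For odd indices, use
$q_{2n+1}^2\le q_{2n}\,q_{2n+2}$ from \eqref{eq:logconvex}.
\end{proof}

\bigskip
\begin{center}
{\large\bf PART II. Graphs, groups, manifolds and the affine recursion}
\end{center}

\section{Random walks on graphs and groups}\label{sec:graphs}

Graphs are assumed to be connected and locally finite. A graph is
\emph{quasi-transitive} if its automorphism group has finitely many orbits of
vertices. For the amenable case, we quote the following classical facts; see
\cite[\S\S5, 10, 12, 14]{Wo} and \cite{VSC}.

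\begin{pro}\label{pro:known}
\emph{(a)} Simple random walk on an amenable quasi-transitive graph has
$\rho=1$. If it is transient, then the graph has at least cubic growth, and
$p_n(x,x)=O(n^{-3/2})$.
\\[5pt]
\emph{(b)} A symmetric, irreducible random walk on a finitely generated
amenable group has $\rho=1$. Unless the group is virtually $\Z^d$ with $d\le2$,
one has $p_n(e,e)=O(n^{-3/2})$.
\end{pro}

We can now settle the conjecture \eqref{eq:conj}.

\begin{thm}\label{thm:graphs}
The bound $p_n(x,x)\le C\rho^nn^{-3/2}$ holds for all $x$ and $n\ge1$
\\[5pt]
\emph{(a)} for simple random walk on every transient quasi-transitive graph, and
\\[5pt]
\emph{(b)} for every symmetric, irreducible random walk on a finitely generated
group that is not virtually $\Z^d$ with $d\le2$.
\end{thm}

\begin{proof}
In case (b), we work on a locally finite Cayley graph, which is amenable if and
only if the group is. Proposition \ref{pro:known} covers the amenable graphs.
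For the others, use the graph metric and the counting measure. The walk is
homogeneous by the observation after Definition \ref{def:hom}. It is
reversible, with $M(x)=\deg(x)$ in case (a) and $M=1$ in case (b). Now apply
Theorem \ref{thm:main}(b) to a finite set $K$ that meets every orbit.
\end{proof}

Next, let $\Gp$ be a second countable, locally compact group. We equip it with
a proper, left-invariant, compatible metric and with left Haar measure, and let
it act on itself from the left. The following link with unimodularity is
classical; compare {\sc Soardi and Woess}~\cite{SW}.

\begin{lem}\label{lem:group}
If the group $\Gp$ is non-amenable or non-unimodular, then it is a
non-amenable space in the sense of Definition \ref{def:nonam}.
\end{lem}

\begin{proof}
For radius $t$, the double integral in that definition is
$\int_{\Bb(e,t)}\|F(\cdot\,v)-F\|_1\,dv$. If $\Delta$ is the modular function,
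then $\|F(\cdot\,v)-F\|_1\ge|\Delta(v)^{-1}-1|\,\|F\|_1\,$. This settles the
non-unimodular case.

Suppose that $\Gp$ is unimodular and that the inequality fails for all $t_0$
and $\kappa$. Then there are probability densities $F_n$ with
$\int_{\Bb(e,n)}\|F_n(\cdot\,v)-F_n\|_1\,dv\le1/n$. Fix a continuous, compactly
supported probability density $f$, and set
$\tilde F_n(x)=\int F_n(xu)f(u)\,du$. When the support of $f(v^{-1}\cdot)$ is
contained in $\Bb(e,n)$, we have
$\|\tilde F_n(\cdot\,v)-F_n\|_1\le\|f\|_\infty/n$. Hence
$\|\tilde F_n(\cdot\,v)-\tilde F_n\|_1\to0$, uniformly for $v$ in compact sets.
This is Reiter's condition, so the group is amenable.
\end{proof}

A probability measure $\mu$ on $\Gp$ is \emph{irreducible} if every non-empty
open set is charged by some convolution power $\mu^{*n}$, $n\ge1$. If $\mu$ has
density $\varphi$, then the right random walk has transition density
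$p(x,y)=\varphi(x^{-1}y)$.

\begin{cor}\label{cor:groups}
Let $\Gp$ be non-amenable or non-unimodular, and let $\mu$ be irreducible.
Suppose that $\Gp$ is discrete, or that $\mu$ has a continuous, compactly
supported density. Then for every compact set $K$,
$$
\sum_{k\ge n}\rho^{-k}\mu^{*k}(K)=O(n^{-1/2}).
$$
If $\mu$ is symmetric, then $\mu^{*n}(K)=O(\rho^nn^{-3/2})$.
\end{cor}

\begin{proof}
We know (H) in the discrete case. In the other case, the densities
$\varphi_j$ of the $\mu^{*j}$ are continuous, and by irreducibility the open sets
$\{\varphi_j>0\}$ cover $\Gp$. So any given compact set carries a positive
lower bound for some $\varphi_1+\dots+\varphi_k\,$. As $\varphi$ is bounded and
compactly supported, (H) follows. A symmetric $\mu$ gives a reversible walk, with
$M=1/\Delta$. Apply Lemma \ref{lem:group} and Theorem \ref{thm:main}, and
integrate over $y\in K$.
\end{proof}

\section{The heat kernel}\label{sec:heat}

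We return to the setting of \S\ref{sec:green}. For symmetric kernels,
non-amenability can be read off from the transition operator $P$ on
$L^2(\Xx,\msf)$.

\begin{lem}\label{lem:gap}
If a homogeneous random walk has a symmetric density $p$ and $\|P\|<1$, then
$\Xx$ is non-amenable and $\rho\le\|P\|$.
\end{lem}

\begin{proof}
Let $\theta(t)=\sup_w\int_{d(w,s)>t}p(w,s)\,ds$. By invariance, we may restrict
$w$ to a fixed ball around $o$. There, $p(w,\cdot)\le C\bar p(o,\cdot)$ by (H).
Hence $\theta(t)\to0$ as $t\to\infty$.

Given an integrable $F\ge0$, put $f=\sqrt F$. Then
$$
\frac12\iint p(w,s)\bigl(f(s)-f(w)\bigr)^2\,ds\,dw
=\|f\|_2^2-\langle Pf,f\rangle\ge(1-\|P\|)\int F.
$$
The pairs with $d(w,s)>t$ contribute at most $\theta(t)\int F$ to the left hand
side. For the other pairs, use that $p$ is bounded and that
$\bigl(f(s)-f(w)\bigr)^2\le|F(s)-F(w)|$. This proves non-amenability, with any
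$t_0$ for which $\theta(t_0)<1-\|P\|$.

Finally, $p(o,\cdot)\in L^2$, and for $n\ge2$ we have
$p_n(o,o)=\langle P^{n-2}p(o,\cdot),p(o,\cdot)\rangle$. Thus $\rho\le\|P\|$.
\end{proof}

\begin{thm}\label{thm:heat}
Let $\Xx$ be a complete, connected Riemannian manifold whose isometry group is
cocompact. Suppose that the bottom $\lambda_0$ of the spectrum of the Laplacian
is positive. Then the heat kernel satisfies
$$
h_t(x,y)\le C\,e^{-\lambda_0t}\,t^{-3/2}\qquad\text{for all }
x,y\in\Xx\text{ and }t\ge1.
$$
\end{thm}

\begin{proof}
Take the Riemannian volume and $p=h_1\,$, so that $p_n=h_n$ and
$\|P\|=e^{-\lambda_0}$. The Ricci curvature is bounded below, so $p$ is
stochastic. The kernel is positive and continuous, and
\begin{equation}\label{eq:cs}
h_t(x,y)^2\le h_t(x,x)\,h_t(y,y).
\end{equation}
By cocompactness, $p$ is therefore bounded, and it is bounded below on pairs at
bounded distance. The parabolic Harnack inequality of {\sc Li and
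Yau}~\cite{LY} gives $h_1(x',y)\le C\,h_2(x,y)$ for all $y$, with $C$ depending
only on $\Xx$ and on an upper bound for $d(x,x')$. Together with symmetry, this
proves (H).

By Lemma \ref{lem:gap}, Theorem \ref{thm:main}(b) and cocompactness,
$h_n(x,x)\le Ce^{-\lambda_0n}n^{-3/2}$ for all $x$ and all integers $n\ge1$.
Since $h_t(x,x)$ decreases in $t$, the result follows from \eqref{eq:cs}.
\end{proof}

This applies to every regular covering of a closed Riemannian manifold for
which $\lambda_0>0$, with no assumption on the sign of the curvature.

\section{The affine stochastic recursion}\label{sec:affine}

The affine group is amenable, but not unimodular. So the log-centered recursion
falls within the scope of Theorem \ref{thm:main}, although its return
probabilities do not decay exponentially. When the factor $\rho^{-k}$ is
omitted, the Harnack condition can be replaced by a weak assumption of absolute
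continuity.

\begin{thm}\label{thm:spread}
Let $\Gp$ be a connected, second countable, locally compact group which is not
unimodular. Let $\mu$ be a probability measure on $\Gp$, and suppose that some
$\mu^{*l}$ dominates a positive multiple of Haar measure on a neighbourhood of
the identity. Then for every compact set $K$,
$$
\sum_{k\ge n}\mu^{*k}(K)=O(n^{-1/2}).
$$
\end{thm}

\begin{proof}
Choose a compact set $K_0$ with $\mu^{*i}(K_0)\ge1/2$ for $i=1,\dots,l$. Then
$\mu^{*k}(K)\le2\,\mu^{*(k+i)}(KK_0)$ for these $i$, and one of the numbers
$k+i$ is a multiple of $l$. So we may assume that $l=1$.

We identify densities with measures. There are $\ep\in(0,1)$ and a continuous
probability density $f$, with compact support $U$ and $f(e)>0$, such that
$\nu=\mu-\ep\,f*f$ is a non-negative measure. Define the probability measures
$$
\tau=\ep\sum_{i=0}^\infty\nu^{*i}\qquad\text{and}\qquad\sigma=f*\tau*f.
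$$

\smallskip\noindent
\emph{Step 1. The random walk with law $\sigma$ is homogeneous.}
All powers of $\sigma$ have bounded, continuous densities, so that we may verify
(H) in terms of measures. Since $\sigma\ge\ep\,f*f$, we have for $j\ge1$
$$
\sigma^{*j}\ge\ep^{j-1}f^{*(2j-1)}*\tau*f,\qquad
\sigma^{*j}\ge\ep^{j-1}f*\tau*f^{*(2j-1)},\qquad
\sigma^{*j}\ge\ep^jf^{*2j}.
$$
By connectedness, the open sets $\{f^{*i}>0\}$ increase to $\Gp$. Hence, for $v$
in a given compact set and $j$ large, all the translates $\de_v*f$ and $f*\de_v$
are dominated by one constant multiple of $f^{*(2j-1)}$. It follows that
$\de_v*\sigma\le C\sigma^{*j}$ and $\sigma*\de_v\le C\sigma^{*j}$, and that the
density of $\sigma^{*j}$ is bounded below on that compact set. As the modular
function is locally bounded, this is (H).

Lemma \ref{lem:group}, Theorem \ref{thm:main}(a) and $\rho\le1$ now give
\begin{equation}\label{eq:sigma}
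\sum_{j\ge n}\sigma^{*j}(UKU)=O(n^{-1/2}).
\end{equation}

\smallskip\noindent
\emph{Step 2. Comparison with $\mu$.}
Expand $f*\mu^{*k}*f$, using $\mu=\ep\,f*f+\nu$ in each of the $k$ factors. Let
$\mu_{k,j}$ be the sum of the terms in which $\ep\,f*f$ is chosen exactly $j$
times. Its total mass is $\Prob[N_k=j]$, where $N_k$ is binomial with parameters
$k$ and $\ep$. Moreover, $\sum_k\mu_{k,j}=\ep^{-1}\sigma^{*(j+1)}$. Since
$\mu^{*k}(K)\le f*\mu^{*k}*f(UKU)$, we obtain
$$
\sum_{k\ge n}\mu^{*k}(K)\le\sum_{k\ge n}\Prob[N_k<\ep k/2]
+\frac1\ep\sum_{j\ge\ep n/2}\sigma^{*(j+1)}(UKU).
$$
The first sum is exponentially small in $n$, and \eqref{eq:sigma} bounds the
second.
\end{proof}

\begin{cor}\label{cor:affine}
Suppose that for some $l$, the law of $(Y_l^0\,,A_l\cdots A_1)$ dominates a
positive multiple of Lebesgue measure near $(0,1)$. Then for every starting
point $(x,a)$ and every compact subset $K$ of the hyperbolic plane, the
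extension \eqref{eq:ext} satisfies
$$
\Prob\bigl[\wh Y_k^{x,a}\in K\text{ for some }k\ge n\bigr]
\le\sum_{k\ge n}\Prob\bigl[\wh Y_k^{x,a}\in K\bigr]=O(n^{-1/2}).
$$
\end{cor}

\begin{proof}
The mappings $z\mapsto Az+B$ with $A>0$ and $B\in\R$ form a connected,
non-unimodular group, which acts simply transitively on the upper half plane.
Let $\mu$ be the law of $z\mapsto A_1z+B_1\,$. Then $\wh Y_k^{x,a}$ is the image
of $x+ia$ under a group element with law $\mu^{*k}$. The elements that send
$x+ia$ into $K$ form a compact set, to which Theorem \ref{thm:spread} applies.
\end{proof}

\begin{rmks}\label{rmk:final}
(a) The exponents in Theorems \ref{thm:main} and \ref{thm:graphs} are attained
on regular trees. The exponent in Theorem \ref{thm:heat} is attained on real
hyperbolic spaces. The order of the series in Corollary \ref{cor:affine} is
attained in the log-centered case by \cite{LP}. The examples of \cite{Bo} and
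\cite{Ca} show that there is no matching lower bound in general.
\\[5pt]
(b) Reversibility enters only through the monotonicity of
$\rho^{-2n}p_{2n}(o,o)$. We do not know whether the pointwise bound of Theorem
\ref{thm:main}(b) holds for all non-reversible walks.
\\[5pt]
(c) Our proof uses homogeneity to compare $G(w,w)$ and $b(w)$ with their values
at $o$, and it uses a density to obtain Lemma \ref{lem:passage}. It therefore
does not cover singular laws on non-discrete groups, nor the hyperbolic
extension of a general Lipschitz SDS. For the latter, no such bound can hold
without further hypotheses, since \cite[\S10]{PW} contains an example in which
the extension is conservative.
\end{rmks}

\end{document}
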